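\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{definition}{Definition}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\e}{\varepsilon}
\newcommand{\he}{\hat\varepsilon}
\newcommand{\G}{\mathfrak G}
\newcommand{\jet}{\mathbf j}

\title{Punctured three-spheres as embedded minimal hypersurfaces in $\R^4$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

{\bf Abstract.} We prove that, for every $k\geq4$, the $3$-sphere with $k$ points removed embeds in $\R^4$ as a complete minimal hypersurface of finite total curvature. Thus the L\'opez--Ros theorem fails for hypersurfaces of $\R^4$, and the topology of the compactification bounds neither the number of ends nor the Morse index. The examples consist of parallel hyperplanes joined by thin necks, most of which follow closed curves that are linked in pairs.

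\medskip

{\bf R\'esum\'e.} Pour tout $k\geq4$, la sph\`ere $S^3$ priv\'ee de $k$ points se plonge dans $\R^4$ comme hypersurface minimale compl\`ete de courbure totale finie. Le th\'eor\`eme de L\'opez--Ros ne s'\'etend donc pas aux hypersurfaces de $\R^4$.

\section{Introduction and statement of results}

In $\R^3$, a complete embedded minimal surface of finite total curvature is strongly constrained by its genus $g$. If $g=0$, it is a plane or a catenoid, by the theorem of L\'opez and Ros \cite{LR}. In general, the number $k$ of its ends and its Morse index are bounded in terms of $g$ \cite{MPR}, and Hoffman and Meeks have conjectured that $k\leq g+2$ (see \cite{HK}).

\medskip

Part of the two dimensional picture survives in $\R^{n+1}$, $n\geq3$, where finite total curvature means $\int|A|^n<\infty$. Among embedded minimal hypersurfaces of finite total curvature, the catenoid is the only one with two ends \cite{Sch} and the only one of index one \cite{CG}. Aryan and McWeeney \cite{AM2} have characterized the hyperplane and the catenoid of $\R^4$ by their second homology, among embedded minimal hypersurfaces of bounded curvature in a slab. Kaabachi and Pacard \cite{KP} have shown that Riemann's periodic examples, which have genus zero and infinitely many ends, exist in every dimension. It is then natural to ask whether a sphere with finitely many punctures, and more than two, can be embedded as well. We show that in $\R^4$ it can.

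\medskip

Points of $\R^4$ are written $(x,z)\in\R^3\times\R$. The $x^1$-axis of $\R^3$ is called {\em the axis}, and $\G$ is the group generated by the reflections $x^2\mapsto-x^2$ and $x^3\mapsto-x^3$. We denote by $M_g$ the connected sum of $g$ copies of $S^1\times S^2$, so that $M_0=S^3$.

\begin{theorem}\label{th:1}
Let $g\geq0$ and $k\geq g+2$, with $k\geq4$ if $g=0$. For all small $\e>0$ there is a complete, properly embedded, $\G$-invariant minimal hypersurface $\Sigma_\e\subset\R^4$ of finite total curvature, with $k$ horizontal hyperplanar ends, which is diffeomorphic to $M_g$ with $k$ points removed. The total curvature and the Morse index of $\Sigma_\e$ tend to infinity as $\e\to0$.
\end{theorem}

So every pair $(g,k)$ which the Hoffman--Meeks conjecture excludes in $\R^3$ occurs in $\R^4$, except possibly $(0,3)$. We do not decide that case, and we do not treat hypersurfaces of dimension $n\geq4$.

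\medskip

The earlier constructions that we know of use necks concentrated at points. The examples of Fakhi and Pacard \cite{FP} are immersed. Coutant \cite{Cou} has obtained embedded examples of finite total curvature by adapting Traizet's method \cite{Tra}, and infinite stacks of hyperplanes are used in \cite{KP} and \cite{AM1}. Such a stack is simply connected only if consecutive hyperplanes are joined by a single neck. In a finite stack of this kind the lowest neck would be pushed by its only neighbor, and could not be in equilibrium. We therefore use necks modelled on $\R\times C$, where $C\subset\R^3$ is the usual catenoid, and placed along closed curves. One such neck, along a circle, creates a summand $S^1\times S^2$. A second one, one level higher, removes this summand if the two curves form a Hopf link. The tension of each curve has to be compensated by the repulsion of the previous neck, which leads to the following notions.

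\medskip

A {\em symmetric curve} is an embedding $\gamma$ of $\R/T\Z$ into one of the planes $\{x^2=0\}$, $\{x^3=0\}$ of $\R^3$, such that $\gamma(-\tau)$ is the mirror image of $\gamma(\tau)$ across the axis. We write $\alpha=|\dot\gamma|$ for its speed, $s$ for arclength, $n$ for a unit normal in the plane, $b$ for a unit normal to the plane, and $\gamma_{ss}=\kappa n$. Its {\em potential} is
\[
V_\gamma(x):=\frac14\int_0^T\frac{\alpha(\tau)^2\,d\tau}{|x-\gamma(\tau)|}.
\]

\begin{definition}
Let $V>0$ be smooth and $\G$-invariant near a symmetric curve $\gamma$, and let $c>0$. The pair $(\gamma,c)$ is {\em balanced} for $V$ if
\begin{equation}\label{eq:bal}
\alpha=c+V(\gamma),\qquad \alpha\kappa=2\,\partial_nV(\gamma).
\end{equation}
It is {\em nondegenerate} if the linearization of (\ref{eq:bal}) with respect to $(\gamma,c)$, among symmetric curves with the same plane and the same period $T$, is injective.

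Set $K_0=\{0\}$ and $V_0=1/|x|$. A {\em chain} of length $m$ is a sequence $(\gamma_j,c_j)_{1\leq j\leq m}$, with images $K_j$ and potentials $V_j=V_{\gamma_j}$, such that $K_j\cap K_{j-1}=\emptyset$ and $(\gamma_j,c_j)$ is balanced for $V_{j-1}$ and nondegenerate.
\end{definition}

Equation (\ref{eq:bal}) says that $\gamma$ is a closed geodesic of the metric $(c+V)^4|dx|^2$, with a particular parametrization.

\begin{theorem}\label{th:2}
Fix a chain of length $m\geq1$ and $m'\in\{m,m+1\}$. If $m'=m+1$, let $K_{m+1}$ be a point outside $K_m$. Take copies $S_0,\dots,S_{m'+1}$ of $\R^3$ and, for $0\leq j\leq m'$, remove a thin tubular neighborhood of $K_j$ from $S_j$ and from $S_{j+1}$ and identify the two boundaries by the identity. For all small $\e$, the resulting manifold embeds properly in $\R^4$ as a $\G$-invariant minimal hypersurface $\Sigma_\e$ of finite total curvature, with $m'+2$ horizontal hyperplanar ends. Its total curvature and its index tend to infinity as $\e\to0$.
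\end{theorem}

Several ingredients come from earlier work. Balancing by electrostatic forces goes back to Traizet \cite{Tra}, and the matching of necks with singular solutions of the linearized equation is used in \cite{KP} and in doubling constructions such as \cite{KZ}. Since $C$ is unstable, a neck along a curve is subject to resonances, as in \cite{MMP}. We handle them, following the idea of del Pino, Kowalczyk and Wei \cite{DKW}, by treating the position of the neck and the amplitude of the unstable mode as separate unknowns. The expansion of Lemma~\ref{le:pot} is of a kind familiar in slender body theory.

\medskip

Section 2 constructs the necks. Section 3 studies the graphs which they connect, and adjusts the curves so that necks and graphs match. Theorem~\ref{th:2} is proved in Section 4. In Section 5 we find chains made of Hopf links and deduce Theorem~\ref{th:1}.

\medskip

Throughout the paper
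\[
\lambda:=\log(1/\e),\qquad \ell:=e^{-\sqrt\lambda}.
\]
We write $A\lesssim B$, or $A=O_*(B)$, if $|A|\leq C\lambda^CB$ with $C$ independent of $\e$. Note that $\ell^\beta\lambda^C\to0$ and $\e^\beta\ell^{-C}\to0$ for all $\beta,C>0$. We fix a smooth function $\chi$ with values in $[0,1]$, equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$. The mean curvature of the graph of $u$ is
\[
\mathcal M(u):=\mathrm{div}\Big(\frac{\nabla u}{\sqrt{1+|\nabla u|^2}}\Big)=\Delta u-\Xi(u),
\]
where $\Xi(u)$ is linear in $\nabla^2u$, with coefficients which vanish to second order at $\nabla u=0$.

\section{The catenoids and minimal hypersurfaces close to them}

\subsection{The Jacobi operator about $\R\times C$}

With $\rho:=\cosh t$, the catenoid $C$ and its unit normal are given by
\[
X_C=(\rho\cos\theta,\rho\sin\theta,t),\qquad \nu=(-\rho^{-1}\cos\theta,-\rho^{-1}\sin\theta,\tanh t).
\]
If $\sigma$ is the coordinate on $\R$, the Jacobi operator of $\R\times C$ is
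\[
L=\partial_\sigma^2+L_C,\qquad L_C=\rho^{-2}(\partial_t^2+\partial_\theta^2+2\rho^{-2}).
\]
The Gauss map turns the quadratic form of $L_C$ into that of $\Delta_{S^2}+2$. Hence $L_C$ has exactly one positive eigenvalue $\omega_0^2$, and is nonpositive on the orthogonal complement of the corresponding eigenfunction $Z$. This is an even function of $t$, which decays with its derivatives faster than any power of $\rho$. We normalize it by $\int Z^2\rho^2dt=1$. The functions
\[
\Phi_1:=\tfrac12\,t\sinh t-\tfrac14\,\rho+\tfrac14\,t^2\rho^{-1},\qquad \Phi_2:=\sinh t+t\rho^{-1}
\]
satisfy
\begin{equation}\label{eq:Phi}
L_C(\Phi_1\cos\theta)=\rho^{-1}\cos\theta,\qquad L_C(\Phi_2\cos\theta)=L_C(\rho^{-1}\cos\theta)=0.
\end{equation}
As in \cite{KP}, we replace $\nu$ by a transverse field. We let $\tilde\nu$ be equal to $\nu$ for $|t|\leq1/2$, to $(0,0,\coth t)$ for $|t|\geq1$, and to a convex combination of the two, with weights depending on $|t|$, in between. Thus $\tilde\nu\cdot\nu=1$.

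\subsection{Linear analysis about $\R\times C$}

Let $\gamma$ be a symmetric curve. We assume fixed bounds on its $\mathcal C^{20}$ norm, on $1/\alpha$, and from below on the radius of its tubular neighborhood. Let $\he$ satisfy $\e\lesssim\he\lesssim\e$ and
\begin{equation}\label{eq:res}
\omega_0T/\he\in\pi+2\pi\Z .
\end{equation}
We set $a:=\he\alpha$ and $\sigma:=\tau/\he$, and a prime denotes $\partial_\sigma$. Choose a constant $C_0$ with $4/C_0\leq\alpha\leq C_0$, and define
\[
\rho_*=\cosh t_*:=C_0\ell/\he,\qquad \chi_*:=1-\chi(2C_0^2\rho/\rho_*).
\]
Then $a\rho_*\geq4\ell$, and $\chi_*=0$ where $a\rho\geq\ell$.

We work on $|t|\leq t_*$ with continuous functions which are even in $\sigma$ and $\theta$, and have period $T/\he$ in $\sigma$. For $f=\sum f_{\omega l}(t)e^{i(\omega\sigma+l\theta)}$ we set
\[
\|f\|:=\sum_{\omega,l}\ \sup_{|t|\leq t_*}|f_{\omega l}(t)|,\qquad f^Z(\sigma):=\frac1{2\pi}\int_{-t_*}^{t_*}\!\int_0^{2\pi}fZ\rho^2\,d\theta\,dt.
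\]
This is a Banach algebra norm. It dominates the sup norm, and it is controlled by the sup norms of the derivatives of order at most three in $(\tau,\theta)$. Let $D:=(\rho\partial_\sigma,\partial_t,\partial_\theta)$, and let $D^2$ be the list $\rho^2\partial_\sigma^2,\ \rho\partial_\sigma\partial_t,\dots,\partial_\theta^2$. Our unknown is a triple $\xi=(\phi,Y,e)$, where $Y$ and $e$ depend only on $\sigma$. We set
\[
|(\phi,Y)|:=\sum_{i=0}^2\big(\|D^i\phi\|+\rho_*^{i-1}\|\partial_\sigma^iY\|\big),\qquad |e|:=\sum_{i=0}^2\|\partial^i_\sigma e\|,
\]
and $|\xi|:=|(\phi,Y)|+|e|$.

\begin{proposition}\label{pr:lin}
For any fixed $k_0\in\R$, the operator
\[
\hat L\xi:=L(\phi-\chi_*Y\rho^{-1}\cos\theta)+\alpha^{-k_0/2}(\partial_\sigma^2+\omega_0^2)(\alpha^{k_0/2}e)\,Z
\]
has a linear right inverse $\mathcal G:f\mapsto(\phi,Y,e)$ such that
\[
|(\phi,Y)|\lesssim\rho_*\|\rho f\|,\qquad |e|\lesssim\e^{-1}\|f^Z\|,\qquad |e|\lesssim\|f^Z\|+\|\partial_\tau f^Z\|.
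\]
\end{proposition}

\begin{proof}
Put $e=\alpha^{-k_0/2}(\partial_\sigma^2+\omega_0^2)^{-1}(\alpha^{k_0/2}f^Z)$. By (\ref{eq:res}), the frequencies $\omega\in(2\pi\he/T)\Z$ stay at distance $\pi\he/T$ from $\pm\omega_0$. Hence
\[
\frac{1+\omega^2}{|\omega_0^2-\omega^2|}\lesssim\min(\e^{-1},1+|\omega|/\he),
\]
which gives both estimates for $e$.

It remains to solve $L(\phi-\chi_*Y\rho^{-1}\cos\theta)=f-f^ZZ$. We do this for a single mode $f(t)e^{i\omega\sigma}\cos l\theta$, $l\geq0$, with $|f|\leq\rho^{-1}$, extended by zero for $|t|>t_*$. We have to solve an equation
\begin{equation}\label{eq:ode}
\partial_t^2\phi-(l^2+\omega^2\rho^2-2\rho^{-2})\phi=F,\qquad |F|\leq C\min(\rho,\rho_*).
\end{equation}
Here $F=\rho^2(f-f^ZZ)$, except that a term involving $Y$ is added in Case 3. Let $G:=1+l^2+\omega^2\rho^2$. It is enough to get $G|\phi|\lesssim\rho_*$ on $[-t_*,t_*]$. Indeed the equation then bounds $\partial_t^2\phi$, and interpolation on intervals of length $G^{-1/2}$ bounds $G^{1/2}\partial_t\phi$.

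\smallskip

{\em Case 1: $l\leq1$ and $|\omega|\rho_*\leq1$.} Take the solution with zero Cauchy data at $t=0$. The integral of $\omega^2\rho^2+2\rho^{-2}$ over $[-t_*,t_*]$ is bounded, so Gronwall's lemma applied to $e^{-|t|}|\phi|$ gives $|\phi|\lesssim\rho$. This suffices since $G\leq3$.

\smallskip

In the other cases we find a solution on $\R$ with $\sup|\phi|\lesssim\rho_*$. This also suffices. Indeed $\partial_t^2(1/G)\leq8/G$, so the left hand side of (\ref{eq:ode}) evaluated on $1/G$ is at most $-1/2$ where $G\geq22$, and the maximum principle applies on that set.

\smallskip

{\em Case 2: $l\geq2$.} The potential in (\ref{eq:ode}) is at least $2$, so there is a solution with $\sup|\phi|\leq\frac12\sup|F|$.

\smallskip

{\em Case 3: $l=1$ and $|\omega|\rho_*>1$.} Since $1/\rho$ is a positive supersolution, the maximum principle holds on $(0,\infty)$. The Dirichlet Green function is dominated by the one for $\omega=0$. The latter is built from $\Phi_2$ and $1/\rho$, and is bounded by $Ce^{-|t-\tilde t|}$. So the Dirichlet problem on $(0,\infty)$ has a solution bounded by $C\rho_*$, and odd reflection settles the odd part of $f$.

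For even $f$, let $\Upsilon>0$ be the solution of the homogeneous equation which decays at $+\infty$. Define the Fourier coefficient $Y$ by
\[
\omega^2Y\int_0^{t_*}\rho\Upsilon\,dt=\int_0^{t_*}\rho^2f\Upsilon\,dt .
\]
Then $\omega^2|Y|\leq1$. Take $F=\rho^2f-\omega^2Y\rho$ on $[0,t_*]$ and $F=0$ beyond. As $\int_0^\infty F\Upsilon=0$, the Dirichlet solution $\tilde\phi$ has zero derivative at $t=0$ and extends evenly. By (\ref{eq:Phi}), $\phi=\tilde\phi-(1-\chi_*)Y/\rho$ solves our problem. The inequalities $\omega^2|Y|\leq1$ and $|\omega|\rho_*>1$ give the required bounds for $Y$ and for $(1-\chi_*)Y/\rho$.

\smallskip

{\em Case 4: $l=0$ and $|\omega|\rho_*>1$.} The operator $L_C-\omega^2$ is invertible on $Z^\perp$. Its solution $\phi\perp Z$, which we may take real, satisfies
\[
\mathcal Q:=\int\big((\partial_t\phi)^2-2\rho^{-2}\phi^2\big)dt+\int\omega^2\rho^2\phi^2dt=-\int\rho^2f\phi\,dt\leq C\rho_*\sup_{|t|\leq t_*}|\phi| .
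\]
The first integral is the form of $-\Delta_{S^2}-2$. On rotationally symmetric functions in $H^1(S^2)$ orthogonal to $Z$, it is nonnegative and vanishes only on multiples of $\tanh t$. By Rellich's theorem it dominates a fixed multiple of $\|\phi-B\tanh t\|^2_{H^1(S^2)}$, for some constant $B$. Therefore $|\phi-B\tanh t|^2\leq C\lambda\mathcal Q$ for $|t|\leq t_*+1$. Since $|\omega|\rho\geq1$ on $[t_*,t_*+1]$, the second integral gives $B^2\leq C\lambda\mathcal Q$. It follows that $|\phi|\lesssim\rho_*$ for $|t|\leq t_*$. The maximum principle extends this bound to $\R$.
\end{proof}

\subsection{Nonlinear analysis along a curve}

Near $\gamma$ we write $x=\gamma(\tau)+y^1n+y^2b$, with $y=(r\cos\theta,r\sin\theta)$. We are given two $\G$-invariant functions on $\{a\leq r\leq r_0\}$, $r_0$ fixed, of the form
\begin{equation}\label{eq:data}
u^\pm=z_0(\tau)+q(\tau)y^1\pm\Big(a\log\frac{2r}a+\frac{a\kappa}2\,y^1\Big(\log\frac{2r}a-\frac12\Big)\Big)+R^\pm .
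\end{equation}
We assume that $\dot z_0,\,q=O_*(\e)$ and $R^\pm=O_*(\e r^2)$, and that these bounds persist after ten derivatives among $\partial_\tau$, $\partial_\theta$, $r\partial_r$. The terms $\mp a\kappa\cos\theta/r$ in $\Delta(\pm a\log r)$ cancel against those coming from $\pm\frac12a\kappa y^1\log r$. Hence
\begin{equation}\label{eq:lap}
\Delta u^\pm=O_*(\e).
\end{equation}

We identify $(y^1,y^2,z)$ with the vector $(y^1n+y^2b,z)\in\R^4$, and denote by $\mathbf e_4$ the vertical unit vector. Functions of $x$ are evaluated at the point with coordinates $(\tau,r=a\rho,\theta)$. With $\phi_1:=(a\kappa\Phi_1+q\Phi_2)\cos\theta$, we define
\begin{align*}
X^0&:=(\gamma,z_0)+a(X_C+\phi_1\tilde\nu)+\big(\chi(t)R^++\chi(-t)R^-\big)\mathbf e_4,\\
X_\xi&:=X^0+a\big((\phi+eZ)\tilde\nu+\chi_*Y\,n\big).
\end{align*}
The formulas for $\Phi_1$ and $\Phi_2$ show that, for $t\geq2$, $X^0$ is the graph of $u^++v^0$, where
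\begin{equation}\label{eq:v0}
v^0=a\big(g_0(t)+(a\kappa\,g_1(t)+q\,g_2(t))\cos\theta\big),
\end{equation}
with $g_0=O(\rho^{-2})$ and $g_1,g_2=O(t^2\rho^{-1})$. The same holds with $u^-$ for $t\leq-2$. Let $H(X)$ be the mean curvature with respect to the normal close to $\nu$. We want to solve
\[
\mathcal H(\xi):=a\big(H(X_\xi)-\chi(t)\Delta u^++\chi(-t)\Delta u^-\big)=0.
\]

\begin{lemma}\label{le:exp}
For a suitable universal constant $k_0$ we have $\mathcal H(\xi)=E+\hat L\xi+B\xi+Q(\xi)$, where $B$ is linear, $Q(0)=0$, and, for $|\xi_1|,|\xi_2|\leq\e$,
\begin{gather*}
\|\rho E\|+\|\rho\,\partial_\tau E\|\lesssim\e^2,\qquad \|\rho(Q(\xi_1)-Q(\xi_2))\|\lesssim(|\xi_1|+|\xi_2|)\,|\xi_1-\xi_2|,\\
\|\rho B\xi\|\lesssim\e|\xi|,\qquad \|(B\xi)^Z\|\lesssim\e|(\phi,Y)|+\e^2|e|.
\end{gather*}
\end{lemma}

\begin{proof}
For a map $X=(x,z)$, let
\[
\jet(X):=a^{-1}\big(\rho^{-1}Dx,\ \rho^{-1}D^2x,\ Dz,\ D^2z\big),
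\]
where horizontal vectors are written in the frame $(\gamma_s,n,b)$. Let $\jet_0$ be the corresponding quantity for the model $(\sigma,X_C)$, with $a=1$ and a constant frame. It is bounded. Writing $H$ as the trace of the second fundamental form, we get
\[
\rho^2aH(X)=\Psi(\rho^{-1},\jet(X)),
\]
with $\Psi$ analytic in a fixed neighborhood of the values of $(\rho^{-1},\jet_0)$. This is uniform as $\rho\to\infty$ because $D^2x$ is paired with the horizontal part of the normal, which is $\rho^{-1}$ times an analytic function of $(\rho^{-1},\jet)$. By Cauchy's estimates, $\Psi$ defines an analytic map on a fixed ball about $\jet_0$ for the norm $\|\cdot\|$.

The differential $d\Psi_0$ at $\jet_0$ sends the jet of a vector field $\zeta$ along the model to $\rho^2L(\zeta\cdot\nu)$. In particular, {\em it involves neither $\partial_\sigma\zeta$ nor the mixed derivatives $\partial_\sigma\partial_t\zeta$, $\partial_\sigma\partial_\theta\zeta$.}

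\smallskip

{\em The error.} The bounds in this step persist after four derivatives in $(\tau,\theta)$, so they imply bounds for $\|\cdot\|$. Let
\[
\mathbf p:=(a\kappa,\ q,\ \alpha'/\alpha,\ z_0'/a)=O_*(\e).
\]
Using $\gamma'=a\gamma_s$ and $n'=-a\kappa\gamma_s$, we find
\begin{equation}\label{eq:jet}
\jet(X^0)=\jet_0+\jet_1+O_*(\e^2\rho^2),\qquad \jet_1=O_*(\e\rho),
\end{equation}
where $\jet_1$ is linear in $\mathbf p$, with coefficients which are universal functions of $(t,\theta)$. By the property of $d\Psi_0$ and by (\ref{eq:Phi}),
\[
d\Psi_0(\jet_1)=\rho^2(L_C\phi_1+a\kappa\,n\cdot\nu)=0.
\]
Together with (\ref{eq:lap}), this gives $E:=\mathcal H(0)=O_*(\e^2)$, which suffices for $|t|\leq2$.

For $t\geq2$ we also have $E=a(\Delta v^0-\Xi(u^++v^0))$. Since $\Xi$ is cubic, $\rho^4E$ is an analytic function of $\rho^{-1}$, $\jet(X^0)$ and the quantities $a^{-1}\rho^2D^iv^0$, $i=1,2$. By (\ref{eq:v0}), the latter have an expansion of the form (\ref{eq:jet}). So $\rho^4E=E_0+E_1+O_*(\e^2\rho^2)$, where $E_0$ and $E_1$ are the terms of order $0$ and $1$ in $\mathbf p$. These terms can also be computed from $E=aH(X^0)-a\Delta u^+$. They vanish for $aH(X^0)$, as just shown, and for $a\Delta u^+$, by the cancellation which gave (\ref{eq:lap}). Thus $E=O_*(\e^2\rho^{-2})$. The case $t\leq-2$ is identical.

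\smallskip

{\em The linear and quadratic terms.} The difference $\jet(X_\xi)-\jet(X^0)$ is linear in $\xi$ and has norm $\lesssim|\xi|$. The analyticity of $\Psi$ then gives the estimate for the remainder $Q$, even with $\rho^2$ in place of $\rho$.

Compare this difference with the model jet of $\zeta=(\phi+eZ)\tilde\nu+\chi_*Yn$. The extra terms arise when $\partial_\sigma$ falls on $a$ or on the frame. Each is $\rho$ times a function of norm $\lesssim\e|\xi|$, except for the term $\chi_*Y(\alpha n)'/\alpha$ in the component $\partial_\sigma x$. That term has norm $\lesssim\ell|\xi|$ and is annihilated by $d\Psi_0$. Moreover $\|\rho^{-1}(\jet(X^0)-\jet_0)\|\lesssim\e$. Consequently
\[
\tilde B\xi:=d\mathcal H(0)\xi-L(\zeta\cdot\nu)\qquad\text{satisfies}\qquad\|\rho\tilde B\xi\|\lesssim\e|\xi| .
\]

Finally let $\xi=(0,0,e)$. By (\ref{eq:jet}) and the decay of $Z$, up to an error of norm $\lesssim\e^2|e|$, the function $(\tilde B\xi)^Z$ is a bilinear expression in $\mathbf p$ and $(e,e',e'')$ with universal constant coefficients. This expression has three symmetries:
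\begin{itemize}
\item replacing $(n,b,\theta)$ by $(-n,-b,\theta+\pi)$ changes the signs of $a\kappa$ and $q$;
\item the reflection $(z,t)\mapsto(-z,-t)$ changes the signs of $q$ and $z_0'/a$;
\item reversing $\sigma$ changes the signs of $\alpha'/\alpha$, $z_0'/a$ and $e'$.
\end{itemize}
So it reduces to $k_0(\alpha'/\alpha)e'$ for some constant $k_0$. With this $k_0$, the difference $\hat L\xi-L(\zeta\cdot\nu)$ is $Z$ times $k_0(\alpha'/\alpha)e'$, again up to an error $\lesssim\e^2|e|$. Both estimates for $B=d\mathcal H(0)-\hat L$ follow.
\end{proof}

We now solve $\xi=-\mathcal G(E+B\xi+Q(\xi))$ in the norm $[\xi]:=\ell^{-1/2}|(\phi,Y)|+|e|$. Recall that $\rho_*\lesssim\ell/\e$. Proposition~\ref{pr:lin}, whose last estimate is used only for $E$, and Lemma~\ref{le:exp} give
\[
[\mathcal GE]\lesssim\e\ell^{1/2},\qquad[\mathcal GB\xi]\lesssim\ell^{1/2}[\xi],
\]
\[
[\mathcal G(Q(\xi_1)-Q(\xi_2))]\lesssim\e^{-1}([\xi_1]+[\xi_2])\,[\xi_1-\xi_2].
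\]
For small $\e$ we therefore have a contraction of the ball $[\xi]\leq\e\ell^{1/4}$. Its fixed point solves $\mathcal H(\xi)=0$.

\subsection{Nonlinear analysis about the $3$-catenoid}

The $3$-catenoid is parameterized by $X_3=(\varphi(t)\vartheta,\psi(t))$, $\vartheta\in S^2$, where $\varphi=(\cosh2t)^{1/2}$ and $\psi=\int_0^t\varphi^{-1}$. As $t\to\pm\infty$ we have $\pm\psi=d-\varphi^{-1}+O(\varphi^{-5})$ for some $d>0$. Let $\mathcal J$ be its Jacobi operator, and define $\tilde\nu$ as before, now equal to $\coth(2t)\,\mathbf e_4$ for $|t|\geq1$. We say that $\phi\in\mathcal C^{i,1/2}_\mu$ if $\varphi^{-\mu}\phi\in\mathcal C^{i,1/2}(\R\times S^2)$. Proposition 2.2 of \cite{KP}, with $n=3$ and $\delta=7/4$, states after conjugation that
\[
\mathcal J:\mathcal C^{2,1/2}_{5/4}\longrightarrow\mathcal C^{0,1/2}_{-3/4}
\]
has a bounded right inverse. By averaging, we take it to commute with $\G$.

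Let $p$ be a point of the axis, $r=|x-p|$, $\e\lesssim\he\lesssim\e$ and $\eta:=(2\he)^{1/2}$. We are given $\G$-invariant functions
\begin{equation}\label{eq:datap}
u^\pm=z_0+q\cdot(x-p)\pm(\eta d-\eta^2/r)+R^\pm ,
\end{equation}
where $z_0\in\R$, $q\in\R^3$, $|q|\lesssim\e$, and $r^i|\nabla^iR^\pm|\lesssim\e r^2$ for $i\leq3$. Consider
\[
X=(p,z_0)+\eta(X_3+\phi\tilde\nu),\qquad\phi=\phi_1+\phi_2+\phi_3 .
\]
Here $\phi_1$ is the Jacobi field of the infinitesimal rotation $(x,z)\mapsto(-zq,q\cdot x)$, and $\eta\phi_2\tilde\nu=(\chi(t)R^++\chi(-t)R^-)\mathbf e_4$. For $\eta\varphi\leq5\ell$ we have
\[
\phi_1=O_*(\e\varphi),\qquad \phi_2=O_*(\e\eta\varphi^2)=O_*(\e\ell\varphi).
\]
By scaling, $\eta H(X)=\mathcal J\phi+\varphi^{-1}Q(\phi/\varphi)$, where $Q$ is a quadratically small map from $\mathcal C^{2,1/2}$ to $\mathcal C^{0,1/2}$ on each $[t-1,t+1]\times S^2$, uniformly in $t$. On the ends, $\mathcal J$ is the flat Laplacian up to a relative error $O(\varphi^{-4})$. Therefore, for $\phi_3=0$,
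\[
\eta\big(H(X)-\chi(t)\Delta u^++\chi(-t)\Delta u^-\big)=O_*(\e\eta\varphi^{-4}+\e^2\varphi^{-1})=O_*(\e\eta\varphi^{-3/4}).
\]
Cut off this error, and the nonlinear terms in $\phi_3$, between $\eta\varphi=4\ell$ and $\eta\varphi=5\ell$, and apply the right inverse. On the ball of radius $\e\eta/\ell$ of $\mathcal C^{2,1/2}_{5/4}$, the resulting map has Lipschitz constant $\lesssim\e$. We obtain $\phi_3$, of norm $\lesssim\e\eta$, such that $H(X)=\chi(t)\Delta u^+-\chi(-t)\Delta u^-$ for $\eta\varphi\leq4\ell$.

\subsection{Local description of the necks near their boundaries}

\begin{proposition}\label{pr:neck}
Let $K$ be a symmetric curve with data (\ref{eq:data}), or a point with data (\ref{eq:datap}), and let $r$ be the distance to $K$. For small $\e$, the construction above gives an embedded $\G$-invariant $\mathcal C^2$ hypersurface over $\{r\leq4\ell\}$, diffeomorphic to $[-1,1]\times\{r=\ell\}$, with the following properties.
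\begin{enumerate}
\item[(i)] Over $\{\ell\leq r\leq4\ell\}$ it consists of the graphs of two functions $u^\pm+v^\pm$, with
\[
\mathcal M(u^\pm+v^\pm)=\Delta u^\pm,\qquad\|v^\pm\|_{\mathcal C^2}\lesssim\e^{11/8}\ell^{-2}.
\]
The functions $v^\pm$ depend continuously on the data.
\item[(ii)] If $\Delta u^\pm=0$ for $r\leq2\ell$, its part $\mathcal N$ over $\{r\leq2\ell\}$ is minimal.
\item[(iii)] Up to $o(\he)$, the height $z$ on $\mathcal N$ lies between its minimum on the lower boundary and its maximum on the upper boundary.
\end{enumerate}
\end{proposition}

\begin{proof}
For a curve, each slice $\sigma=\mathrm{const}$ of $X_\xi$ lies in the normal hyperplane at $\gamma(\tau)$, so different slices are disjoint. After translation and division by $a$, a slice differs from $X_C$ by $O_*(\ell)$ in the $\mathcal C^1$ norm in $(t,\theta)$. Hence it is embedded, and $z=z_0+a(t+o(1))$. For $a\rho\geq\ell$ all displacements are vertical, and (\ref{eq:v0}) and $|\xi|\leq\e$ give $D^iv^\pm=O_*(\e^2)$ for $i\leq2$.

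For a point, $\phi\to0$ uniformly in $\mathcal C^1$, so the hypersurface is embedded, and $z=z_0+\eta\psi(t)+O_*(\e\ell)$. On the ends, $\phi_1\tilde\nu=(\varphi\,q\cdot\vartheta+O_*(\e\varphi^{-2}))\mathbf e_4$. So for $\ell\leq r\leq4\ell$,
\[
v^\pm=\eta\,O_*(\varphi^{-5}+\e\varphi^{-2}+\e\eta\varphi^{5/4})=O_*(\e^{11/8}),
\]
with corresponding bounds for two derivatives. The remaining assertions follow from the equations we have solved, and from the continuity of fixed points of contractions with respect to parameters.
\end{proof}

\section{Hypersurfaces which are graphs over a hyperplane}

\subsection{The potential of a curve}

For $|h|\leq T/2$ and small $y$, we have $|\gamma(\tau)+y^1n+y^2b-\gamma(\tau+h)|^2=r^2+h^2\Gamma$, where
\[
\Gamma(\tau,h,y)=\Big|\int_0^1\dot\gamma(\tau+uh)\,du\Big|^2-2(y^1n+y^2b)\cdot\int_0^1(1-u)\ddot\gamma(\tau+uh)\,du
\]
is positive. Set $F(\tau,h,y):=\alpha(\tau+h)^2\,\Gamma^{-1/2}$ and
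\[
\Lambda(\tau,y):=F(\tau,0,y)\log\big(T\sqrt{\Gamma(\tau,0,y)}\big)+\frac12\int_{-T/2}^{T/2}\frac{F(\tau,h,y)-F(\tau,0,y)}{|h|}\,dh .
\]
We denote by $\Lambda_0(\gamma)$ and $\Lambda_1(\gamma)$ the values of $\Lambda$ and $\partial_{y^1}\Lambda$ at $y=0$.

\begin{lemma}\label{le:pot}
Under the bounds on $\gamma$ assumed in \S2.2,
\[
-2V_\gamma=\alpha\big(1+\tfrac12\kappa y^1\big)\log r-\Lambda_0-\Lambda_1y^1+O(r^2|\log r|),
\]
and the bound on the remainder persists after ten derivatives among $\partial_\tau$, $\partial_\theta$, $r\partial_r$.
\end{lemma}

\begin{proof}
We have $2V_\gamma=\frac12\int\alpha(\tau+h)^2(r^2+h^2\Gamma)^{-1/2}dh$. Treat $r$ and $y$ as independent variables. Away from $h=0$ the integrand is smooth in $r^2$. Near $h=0$, the substitution $\tilde h=h\sqrt\Gamma$ gives an integral $\int A(\tilde h)(r^2+\tilde h^2)^{-1/2}d\tilde h$, where $A$ has compact support, depends on the parameters $(\tau,y)$, and satisfies $A(0)=F(\tau,0,y)$.

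Write the even part of $A$ as $A(0)$ times a cutoff function, plus $\tilde h^2\tilde A$. The first term contributes $-2A(0)\log r$ plus a smooth function of $r^2$. The second contributes a constant plus $O(r^2|\log r|)$, because
\[
(r^2+\tilde h^2)^{-1/2}-|\tilde h|^{-1}=O\big(r^2|\tilde h|^{-1}(r^2+\tilde h^2)^{-1}\big).
\]
These bounds persist under $r\partial_r$ and under differentiation in the parameters.

To identify the constant term, subtract from the original integrand the one in which $\alpha$ and $\Gamma$ are frozen at $h=0$, and let $r\to0$ by dominated convergence. This gives
\[
-2V_\gamma=F(\tau,0,y)\log r-\Lambda(\tau,y)+O(r^2|\log r|).
\]
Since $F(\tau,0,y)=\alpha(1-\kappa y^1)^{-1/2}$ and $\Lambda$ does not depend on $y^2$, it remains to expand in $y^1$.
\end{proof}

\subsection{The approximate sheets}

We fix a chain $(\gamma_j^*,c_j^*)$, with periods $T_j$, and $m'\in\{m,m+1\}$. From now on $(\gamma_j,c_j)$ denotes a nearby family with the same periods, and $K_j$, $V_j$ are its images and potentials.

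If $m'=m+1$, observe that the potential of $\gamma_m^*$ tends to $+\infty$ at both ends of the open segment of the axis bounded by this curve. So the segment contains a closed interval $I=[p_-,p_+]$ such that
\begin{equation}\label{eq:I}
\partial_1V_m(p_-)<0<\partial_1V_m(p_+)
\end{equation}
for all $\gamma_m$ close to $\gamma^*_m$. For $p\in I$ we set $K_{m+1}=\{p\}$ and $V_{m+1}=1/|x-p|$. If $m'=m$, the parameter $p$ is to be ignored.

For $0\leq j\leq m'$, choose $\e_j=\e\lambda^{-j}(1+o(1))$ in such a way that $(\e_j,T_j)$ satisfies (\ref{eq:res}) for $1\leq j\leq m$. Set $P_j:=-2\e_jV_j$, and $P_{-1}=P_{m'+1}=0$.

Let $N$ be a large integer, to be fixed in Proposition~\ref{pr:match}. Let $\mathcal C^{N,1/2}_\mu(\R^3)$ be the H\"older space with norm
\[
\|f\|_{\mathcal C^{N,1/2}(B_2)}+\sup_{R\geq1}R^{-\mu}\|f(R\,\cdot)\|_{\mathcal C^{N,1/2}(B_2\setminus B_1)}.
\]
The Laplacian is an isomorphism from $\mathcal C^{N+2,1/2}_{-1/2}$ to $\mathcal C^{N,1/2}_{-5/2}$, as one sees with the barrier $(1+|x|^2)^{-1/4}$. Let $\mathcal B$ be the set of families $f=(f_0,\dots,f_{m'+1})$ of $\G$-invariant functions of norm at most $\e^{5/4}$ in $\mathcal C^{N,1/2}_{-5/2}$. For $f\in\mathcal B$ we put $w_i:=\Delta^{-1}f_i$ and
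\[
u_i:=A_i+P_{i-1}-P_i+w_i,\qquad0\leq i\leq m'+1 .
\]
The constants $A_1,\dots,A_{m+1}$ are given by $A_1=0$ and $A_{j+1}-A_j=2\e_{j-1}c_j$. The terms $A_0$, and $A_{m+2}$ if $m'=m+1$, are affine functions defined below. Away from $K_{i-1}\cup K_i$ we have $\Delta u_i=f_i$.

Near $K_j$, the function $u_j+u_{j+1}$ is regular, and so is $U_j:=\frac12(u_{j+1}-u_j)-P_j$. If $K_j$ is a point, we set $\eta_j:=(2\e_j)^{1/2}$ and define the affine function by requiring that
\[
U_j=\eta_jd\quad\text{and}\quad\nabla U_j=0\qquad\text{at }K_j .
\]
Then $(u^+,u^-)=(u_{j+1},u_j)$ has the form (\ref{eq:datap}) with $\he=\e_j$. The affine functions have gradient $O_*(\e)$, and
\begin{equation}\label{eq:tilt}
\nabla A_{m+2}=-2\e_m\big(\nabla V_m(p)+o(1)\big).
\end{equation}

If $K_j$ is a curve, then
\[
U_j=\e_{j-1}(c_j+V_{j-1})-\tfrac12P_{j+1}+\tfrac12(w_{j+1}-w_j).
\]
By Lemma~\ref{le:pot} and Taylor's formula, $(u_{j+1},u_j)$ has the form (\ref{eq:data}), with $\he=\e_j$ and $a=\e_j\alpha_j$, provided that the equations
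\begin{equation}\label{eq:match}
U_j-\e_j\Lambda_0(\gamma_j)=a\log\frac2a,\qquad\partial_nU_j-\e_j\Lambda_1(\gamma_j)=\frac{a\kappa_j}2\Big(\log\frac2a-\frac12\Big)
\end{equation}
hold along $\gamma_j$ up to $O(\e^4)$ in $\mathcal C^{10}$.

\subsection{Nonlinear analysis of the matching conditions}

Let $\mathcal P_j:=(\alpha_j-c_j-V_{j-1}(\gamma_j),\ \alpha_j\kappa_j-2\partial_nV_{j-1}(\gamma_j))$. A symmetric variation of $\gamma_j$ has an odd tangential component $\zeta_1$ and an even normal component $\zeta_2$. Modulo compact terms, the differential of $\mathcal P_j$ with respect to $(\gamma_j,c_j)$ is
\[
(\zeta_1,\zeta_2,\delta c)\mapsto\big(\dot\zeta_1-\delta c,\ \alpha_j^{-1}(\ddot\zeta_2-\zeta_2)\big).
\]
So it has index zero from $\mathcal C^2\times\R$ to the even elements of $\mathcal C^1\times\mathcal C^0$, and nondegeneracy means that it is an isomorphism. Since $\mathcal P=(\mathcal P_j)_j$ is triangular, its differential $d\mathcal P$ at the chain is an isomorphism too.

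\begin{proposition}\label{pr:match}
For every small $\delta>0$ there is $N$ such that the following holds for small $\e$. To each $(f,p)\in\mathcal B\times I$ one can associate a family $(\gamma_j,c_j)$, which is $\delta$-close to the chain in $\mathcal C^2$, is uniformly bounded in $\mathcal C^{21}$, and satisfies (\ref{eq:match}) up to $O(\e^4)$ in $\mathcal C^{10}$. It depends continuously on $p$ and on $(w_i)\in\mathcal C^{N+2}_{loc}$.
\end{proposition}

\begin{proof}
We have $\e_j/\e_{j-1}=(1+o(1))/\lambda$, hence $(\e_j/\e_{j-1})\log(2/a)=1+o(1)$. After division by $\e_{j-1}$, the system (\ref{eq:match}) therefore reads
\begin{equation}\label{eq:red}
\mathcal P_j(\gamma,c)=\mathcal E_j(\gamma)-\frac{\e_j}{\e_{j-1}}\,(\Lambda_0,2\Lambda_1)(\gamma_j).
\end{equation}
Here $\mathcal E_j$ is an expression of the same order as $\mathcal P_j$, whose coefficients tend to zero with $N$ derivatives as $\e\to0$.

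The operators $\Lambda_0,\Lambda_1$ lose a logarithmic amount of regularity, so we regularize them. Let $\beta>0$ be small, and let $S$ be the Fourier multiplier in $\tau$ with symbol $1-\chi(\e^\beta|\cdot|)$. With $C$ independent of $i$,
\[
\|S\gamma\|_{\mathcal C^i}+\e^\beta\|S\gamma\|_{\mathcal C^{i+1}}\leq C\|\gamma\|_{\mathcal C^i}.
\]
We solve (\ref{eq:red}) with $(\Lambda_0,2\Lambda_1)(S\gamma_j)$ on the right hand side.

The integrals in $\Lambda_0$ and $\Lambda_1$ have the form $\int(G(\tau,h)-G(\tau,0))|h|^{-1}dh$. The function $G$ depends smoothly on values and averages of derivatives of the curve, of order at most $1$ for $\Lambda_0$ and at most $2$ for $\Lambda_1$. The range $|h|\geq\e^\beta$ contributes at most $(4\beta\lambda+C)\sup|G|$. The range $|h|\leq\e^\beta$ contributes at most $2\e^\beta\sup|\partial_hG|$, and the factor $\e^\beta$ pays for the extra derivative of $S\gamma$. The same splitting applies after differentiation in $\tau$ or in $\gamma$. In a $\tau$-derivative of $G$, the highest derivative of the curve appears linearly, with a coefficient bounded in terms of the chain only. We conclude that there is $C_1$, depending only on the chain, such that:
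\begin{itemize}
\item on the $\delta$-ball of $\mathcal C^2$, the right hand side has norm and Lipschitz constant at most $C_1\beta+o(1)$, as a map into $\mathcal C^1\times\mathcal C^0$;
\item if in addition $\|\gamma\|_{\mathcal C^i}\leq M_i$ for $3\leq i\leq N$, its norm in $\mathcal C^{i-1}\times\mathcal C^{i-2}$ is at most $C_1\beta M_i+C(i,M_{i-1})+o(1)$.
\end{itemize}
The part of $\mathcal P$ beyond its linearization at the chain has Lipschitz constant $O(\delta)$, and satisfies the second bound with $\delta$ in place of $\beta$. When $d\mathcal P$ is inverted, the highest derivative of the solution is read off from the equations, again with a coefficient independent of $i$.

Take $\delta$ small, then $\beta\ll\delta$, then $N\geq22+3/\beta$, and then $M_3,\dots,M_N$ large, one after the other. For small $\e$, the iteration obtained by inverting $d\mathcal P$ is a contraction of the $\delta$-ball, and it preserves the bounds $M_i$. Its fixed point is thus bounded in $\mathcal C^{N-1}$, and depends continuously on the parameters in $\mathcal C^2$, hence in $\mathcal C^{20}$. Finally $\|S\gamma_j-\gamma_j\|_{\mathcal C^{20}}\leq C\e^3$, so removing $S$ changes (\ref{eq:match}) by $O(\e^4)$ in $\mathcal C^{10}$.
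\end{proof}

We fix $\delta$ so small that (\ref{eq:I}) holds, the $c_j$ stay bounded away from zero, the curves stay uniformly embedded, and consecutive $K_j$ stay uniformly apart and keep their isotopy class as a pair.

\section{The connected sum construction}

We now prove Theorem~\ref{th:2}. Given $(f,p)\in\mathcal B\times I$, take the curves provided by Proposition~\ref{pr:match}. Apply Proposition~\ref{pr:neck} at each $K_j$ with $(u^+,u^-)=(u_{j+1},u_j)$. This gives necks $\mathcal N_j$ and functions $v_j^\pm$.

Let $r_j$ be the distance to $K_j$, and let $\chi_j$ be the radial mollification, at scale $\ell/2$, of the characteristic function of $\{r_j<5\ell/2\}$. It equals $1$ for $r_j\leq2\ell$ and $0$ for $r_j\geq3\ell$. On $\{r_{i-1}\geq\ell,\ r_i\geq\ell\}$ we define
\[
\hat u_i:=u_i+\chi_{i-1}v_{i-1}^++\chi_iv_i^-,\qquad\hat f_i:=f_i-\mathcal M(\hat u_i),
\]
omitting the terms and conditions which refer to necks that do not exist. By Proposition~\ref{pr:neck}(i), $\hat f_i$ vanishes where $r_{i-1}\leq2\ell$ or $r_i\leq2\ell$, and we extend it by zero to $\R^3$. If $m'=m+1$, we also let $\hat p$ be the point of $I$ closest to $p+\e_m^{-1}\nabla A_{m+2}$. By symmetry, $\nabla A_{m+2}$ is parallel to the axis.

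\begin{lemma}
For small $\e$, the map $(f,p)\mapsto(\hat f,\hat p)$ has a fixed point in $\mathcal B\times I$.
\end{lemma}

\begin{proof}
Since $\Delta u_i=f_i$, we have
\[
\hat f_i=\Xi(\hat u_i)-\Delta(\chi_{i-1}v_{i-1}^++\chi_iv_i^-).
\]
On the annular regions, $u^\pm+v^\pm$ has a gradient of size $\e\ell^{-C}$ in $\mathcal C^1$, and its mean curvature is one of the $f_i$. Schauder estimates bound this gradient by $\e\ell^{-C}$ in $\mathcal C^{N+1,1/2}$ on a slightly smaller region. The equation $\Delta v^\pm=\Xi(u^\pm+v^\pm)$ then bounds $v^\pm$ by $\e^{11/8}\ell^{-C}$ in $\mathcal C^{N+2,1/2}$ on $\{3\ell/2\leq r\leq7\ell/2\}$.

At infinity, $\nabla u_i=O_*(\e)$ and $\nabla^2u_i=O_*(\e|x|^{-5/2})$, with the corresponding bounds for higher derivatives. So $\Xi(\hat u_i)$ contributes at most $\e^3\ell^{-C}$ to the norm of $\hat f_i$. This norm is therefore at most $\e^{11/8}\ell^{-C}\leq\e^{5/4}$, and $\mathcal B\times I$ is mapped into itself.

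For the topology of locally uniform convergence, $\mathcal B\times I$ is compact and convex. Along a convergent sequence, the $w_i$ converge in $\mathcal C^{N+2}_{loc}$. Hence the curves, the $\chi_j$ and the $v_j^\pm$ converge, and by compactness so do the $\hat f_i$. The Schauder--Tychonoff theorem applies.
\end{proof}

At a fixed point we have $\mathcal M(\hat u_i)=0$, and $f_j=f_{j+1}=0$ on $\{r_j\leq2\ell\}$. By Proposition~\ref{pr:neck}(ii), the necks $\mathcal N_j$ are minimal. We call {\em sheet $i$} the graph of $\hat u_i$ over $\{r_{i-1}\geq2\ell,\ r_i\geq2\ell\}$. Necks and sheets fit together into a properly immersed $\mathcal C^2$, hence smooth, minimal hypersurface $\Sigma_\e$. It has the diffeomorphism type described in Theorem~\ref{th:2}. On each end $\nabla^i(\hat u_j-A_j)=O(|x|^{-1/2-i})$ for $i\leq2$, so the total curvature is finite.

\medskip

{\em The ends are horizontal.} Only the lowest end and, if $m'=m+1$, the highest end need to be considered. By (\ref{eq:I}) and (\ref{eq:tilt}), $\hat p=p$ is impossible at an endpoint of $I$. So $p$ is interior and $\nabla A_{m+2}=0$.

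Next consider the flux of an end, that is, the integral of the conormal over a large cross section. It is normal to the asymptotic hyperplane, since the slope with respect to this hyperplane is $O(|x|^{-3/2})$. The fluxes of all ends add up to zero, so the flux of the lowest end is vertical. It equals the flux through the waist of $\mathcal N_0$, which has length $4\pi\eta_0^2(1+o(1))\neq0$. Hence $A_0$ is constant.

\medskip

{\em The hypersurface is embedded.} Let $d_j:=A_{j+1}-A_j$. This is $2\e_{j-1}c_j$ if $K_j$ is a curve, and $2\eta_jd+O_*(\e)$ if $K_j$ is a point. In both cases $d_j\geq\lambda\e_j/C$. On $\{r_j\geq2\ell\}$ we have $0<-P_j=o(d_j)$, because $|P_j|\leq C\e_j\sqrt\lambda$ for a curve and $|P_j|\leq C\e_j/\ell$ for a point. The terms $w_i$ and $\chi_jv_j^\pm$ are $O(\e^{5/4})$.

Set $z_j:=(A_j+A_{j+1})/2$, with $z_{-1}=-\infty$ and $z_{m'+1}=+\infty$. The preceding bounds show that sheet $i$ lies in the slab $z_{i-1}<z<z_i$.

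Now consider $\mathcal N_j$. If $j\geq1$, its lower boundary is above the level $A_j-o(d_{j-1})$. Its upper boundary is below the level $A_{j+1}+o(\e_j)$, since $P_j<0$ and $P_{j+1}=O(\e_{j+1})$ there. If $j<m'$, we have $d_{j+1}\geq\e_j/C$. So, by Proposition~\ref{pr:neck}(iii), $\mathcal N_j$ lies in the slab $z_{j-1}<z<z_{j+1}$.

Thus the sheets are pairwise disjoint, and the interior of $\mathcal N_j$ could only meet sheets $j$ and $j+1$ or the necks $\mathcal N_{j\pm1}$. All of these project to the complement of $\{r_j<2\ell\}$. Since each neck is embedded, so is $\Sigma_\e$.

\medskip

Finally, after division by $a$, the neck $\mathcal N_1$ converges in $\mathcal C^2$ to $\R\times C$ near every point of its waist. A large compact piece of $\R\times C$ is unstable and has $\int|A|^3>0$, and $\mathcal N_1$ contains at least $1/(C\e_1)$ disjoint almost homothetic copies of it. So the index and the total curvature tend to infinity. This proves Theorem~\ref{th:2}. \hfill$\Box$

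\section{Chains of linked curves}

\begin{lemma}\label{le:circle}
The unit circle of $\{x^3=0\}$, with $\alpha=2$ and $c=1$, is balanced for $V_0$ and nondegenerate.
\end{lemma}

\begin{proof}
With the inward normal, $\kappa=\partial_nV_0=1$ and $\partial_n^2V_0=2$, so (\ref{eq:bal}) holds. In the notation of \S3.3, the linearized equations are
\[
\dot\zeta_1-2\zeta_2=\delta c+\zeta_2,\qquad2\partial_s^2\zeta_2-\zeta_2=-\delta c .
\]
The second gives $\zeta_2=\delta c$, and then the first gives $\dot\zeta_1=4\,\delta c$. As $\zeta_1$ is periodic and odd, everything vanishes.
\end{proof}

The next lemma is the reason why spheres can be obtained.

\begin{lemma}\label{le:hopf}
Let $V$ be the potential of the circle of Lemma~\ref{le:circle}. There is a nondegenerate balanced pair for $V$ whose curve lies in $\{x^2=0\}$ and forms a Hopf link with the circle.
\end{lemma}

\begin{proof}
In the plane $\{x^2=0\}$ we use the bipolar coordinates $(\xi,\psi)\in(\R\times\R/2\pi\Z)\setminus\{(0,0)\}$:
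\[
x^1=\frac{\sinh\xi}\Omega,\qquad x^3=\frac{\sin\psi}\Omega,\qquad\Omega:=\cosh\xi-\cos\psi .
\]
Then $|dx|^2=\Omega^{-2}(d\xi^2+d\psi^2)$. The two points of the circle in this plane correspond to $\xi=\pm\infty$, and the rest of the axis to $\psi\in\{0,\pi\}$. The squared distance to the point of the circle with angle $\vartheta$ is $2(\cosh\xi-\sinh\xi\cos\vartheta)/\Omega$. Hence $V=A\,\Omega^{1/2}W(\xi)$ for a constant $A>0$, where
\[
W=\frac1{2\pi}\int_0^{2\pi}\frac{d\vartheta}{\sqrt{\cosh\xi-\sinh\xi\cos\vartheta}}={}_2F_1(\tfrac12,\tfrac12;1;-Y^2),\qquad Y:=\sinh\frac\xi2 ,
\]
is the Legendre function of degree $-1/2$. From $W=1-\frac14Y^2+\frac9{64}Y^4+O(Y^6)$ we get
\begin{equation}\label{eq:W}
(1+Y^2)\,W^4=1-\tfrac1{16}Y^4+O(Y^6).
\end{equation}

Let $\delta>0$ be small and $c=A\mu\delta^4$. The metric $(c+V)^4|dx|^2$ is a constant multiple of $(W+\mu\delta^4\Omega^{-1/2})^4(d\xi^2+d\psi^2)$. Its geodesics of the form $\xi=\xi(\psi)$ solve
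\begin{equation}\label{eq:geo}
\xi''=2(1+\xi'^2)\,(\partial_\xi-\xi'\partial_\psi)\log\big(W+\mu\delta^4\Omega^{-1/2}\big),
\end{equation}
where a prime now denotes $d/d\psi$. We solve this on $[0,\pi]$ with $\xi(\pi)=\delta$ and $\xi'(\pi)=0$, and we look for $\mu>0$ such that $\xi'(0)=0$.

\smallskip

{\em The case $\mu=0$.} Call $\xi_0$ the solution. It has the first integral $W^4/(1+\xi'^2)$. With $Y_0=\sinh(\delta/2)$, (\ref{eq:W}) gives
\[
4Y'^2=(Y_0^2-Y^2)\big(1+\tfrac1{16}(Y_0^2+Y^2)+O(\delta^4)\big).
\]
So $Y$ decreases from $Y_0$ to $0$ over an interval of length
\[
\int_0^{Y_0}\frac{2\,dY}{\sqrt{Y_0^2-Y^2}}\Big(1-\frac{Y_0^2+Y^2}{32}+O(\delta^4)\Big)=\pi-\frac{3\pi}{256}\,\delta^2+O(\delta^4).
\]
Thus $\xi_0$ changes sign slightly before reaching $\psi=0$, and
\[
\xi_0(0)=-B\delta^3+O(\delta^5),\qquad\xi_0'(0)=\frac\delta2+O(\delta^3),\qquad B:=\frac{3\pi}{512}.
\]
In particular, $\Omega(\xi_0(\psi),\psi)$ is comparable to $(\delta^3+\psi)^2$ on $[0,\pi]$.

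\smallskip

{\em The case of complex $\mu$ with $|\mu|\leq1$.} As long as $|\xi-\xi_0|\leq\delta^{7/2}$ and $|\xi'|\leq1$, we have $\Omega(\xi,\psi)=\Omega(\xi_0,\psi)(1+O(\delta^{1/2}))$. So the term with $\mu$ changes the right hand side of (\ref{eq:geo}) by $O(\delta^4(\delta^3+\psi)^{-2})$. Gronwall's lemma gives
\[
|\xi-\xi_0|\leq C\delta^4|\log\delta|,\qquad|\xi'-\xi_0'|\leq\frac{C\delta^4}{\delta^3+\psi}+C\delta^4|\log\delta|\leq C\delta .
\]
The solution therefore exists on $[0,\pi]$ and is holomorphic in $\mu$. Integrate (\ref{eq:geo}) over $[0,\pi]$ and substitute $\psi=\delta^3h$ in the term with $\mu$. Near the origin $\Omega\sim(\xi^2+\psi^2)/2$, so dominated convergence gives, uniformly in $\mu$,
\[
\lim_{\delta\to0}\frac{\xi'(0)}\delta=\frac12-2\sqrt2\,\mu\int_0^\infty\frac{B\,dh}{(B^2+h^2)^{3/2}}=\frac12-\frac{2\sqrt2}B\,\mu .
\]
By Rouch\'e's theorem, for small $\delta$ the function $\mu\mapsto\xi'(0)$ has a unique zero $\mu(\delta)$ in the disc. This zero is simple, real, smooth in $\delta$, and close to $B/(4\sqrt2)>0$.

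\smallskip

Reflecting across the axis, we get a closed geodesic. It is a graph over the whole circle $\R/2\pi\Z$, and it avoids $(0,0)$ since $\xi(0)\neq0$. So it is embedded and encloses exactly one of the points $(\pm1,0,0)$. Hence it forms a Hopf link with the circle. Parameterized with speed $c+V$, it is a balanced symmetric curve.

It remains to choose $\delta$ so that it is nondegenerate. Consider the nearby geodesics which leave the axis orthogonally, parameterized with speed $c+V$. They depend on the starting point and on $c$. Let $T/2$ be the time at which they return to the axis, and $\Theta=\arctan\xi'(0)$ the angle at which they do so. A symmetric solution of the linearized system (\ref{eq:bal}) is determined by the variations of the starting point and of $c$. It has period $T$ if and only if the corresponding variations of $T$ and $\Theta$ vanish. So we need $dT$ and $d\Theta$ to be independent.

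We have $\partial_c\Theta\neq0$ because the zero $\mu(\delta)$ is simple, and $\Theta=0$ along our family. As $\delta\to0$, the curve reaches a distance of order $\delta^{-3}$ from the origin, while $c+V$ stays bounded on it. Hence $T\to\infty$, and $dT/d\delta\neq0$ along the family for some $\delta$. For this value, $dT$ and $d\Theta$ are independent.
\end{proof}

\begin{proposition}\label{pr:chain}
For all $g,g'\geq0$ there is a chain of length $g+2g'$ which splits into consecutive blocks: $g$ single curves and $g'$ Hopf links. Each block is separated by a sphere from the set $K_j$ which precedes it.
\end{proposition}

\begin{proof}
Suppose that $(\gamma,c)$ is balanced for $V$ and nondegenerate, and let $A,R>0$. Then $(R\gamma(A\,\cdot/R),Ac)$ is balanced for $AV(\cdot/R)$ and nondegenerate, and its potential is $AV_\gamma(\cdot/R)$. Also, by \S3.3 and the implicit function theorem, a nondegenerate balanced pair persists, and stays nondegenerate, under small $\G$-invariant perturbations of the potential.

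Let $V$ be the last potential of a chain already constructed, or $V_0$ at the start. Then $V\sim M/|x|$ at infinity, for some $M>0$. As $R\to\infty$, the functions $(R/M)V(R\,\cdot)$ converge to $V_0$, smoothly away from the origin. For large $R$, Lemma~\ref{le:circle} gives a nondegenerate balanced curve for this potential, close to the unit circle. The potential of that curve is close to the one in Lemma~\ref{le:hopf}. So it admits in turn a nondegenerate balanced curve, and the two curves form a Hopf link. After scaling back, we may append to the chain either the first curve or both. They stay at a distance of order $R$ from the origin, so a sphere separates them from the previous curve.
\end{proof}

\noindent{\em Proof of Theorem~\ref{th:1}.} Write $k-g-2=2g'+\iota$ with $\iota\in\{0,1\}$. The assumptions imply that $m:=g+2g'\geq1$. Apply Theorem~\ref{th:2} to the chain of Proposition~\ref{pr:chain}, with $m'=m+\iota$. We obtain a hypersurface with $k$ ends.

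To identify it, add a point at infinity to each $S_i$. The separating spheres decompose the resulting closed manifold as a connected sum. There is one summand for each point neck and one for each block, obtained by performing the construction of Theorem~\ref{th:2} on that point or block alone.

A point gives $S^3$. A single curve is planar, hence unknotted, and gives the double of a solid torus, which is $S^1\times S^2$. A Hopf link $K\cup K'$ gives three pieces: the exteriors of $K$, of $K\cup K'$ and of $K'$. The middle one is the product of a torus with an interval, and the other two are solid tori. Their meridian discs are bounded by the longitudes of $K$ and of $K'$. In the middle piece the longitude of $K'$ is isotopic to the meridian of $K$, so the two boundary curves meet exactly once. This summand is therefore $S^3$, and the closed manifold is $M_g$. \hfill$\Box$

\end{document}
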